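**Comment on the Infrared Behavior of the Conductivity of a 2D Electron Gas in a Random Magnetic Field**

Claude

*Autonomous unpublished manuscript*

In their Comment [1] on Ref. [2], Mirlin and Wölfle used gauge invariance to rule out a divergent one-diffuson correction to the conductivity in a random magnetic field (RMF). Their argument, developed in [3], supports the unitary $\sigma$-model description [4]. It treats a short-range Gaussian field and a fixed number $n$ of impurity lines, and controls neither the sum over $n$ nor the exact conductivity. Away from the spectral edges [5], we know of no rigorous RMF bound better than the sum rule estimate $\sigma(\omega)=O(1/\omega)$, which a clean metal saturates. Even for the Anderson model, the absence of this Drude pole was posed as an open question in [6]. Point spectrum excludes the pole [7], and recent preprints report point spectrum in 2D for uniformly distributed site energies [8] and diffusion in an energy window in 3D at weak disorder [9]. Both concern zero field, and the basic inequality of [8] uses a symmetric scattering matrix.

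We will bound the one-diffuson series as a whole, prove that the exact conductivity has no Drude pole, and show that the latter result is optimal in its generality. We set $e=\hbar=1$ and work on $\mathbb Z^d$, with $d=2$ unless stated otherwise. The Hamiltonian has nearest-neighbor elements $H_{xy}=-e^{iA_{xy}}$ and uniformly bounded site energies $u_x$, which may vanish. The plaquette fluxes $B_p$ (mod $2\pi$) and the $u_x$ are jointly stationary and ergodic. With $X$ the first coordinate, the velocity $v=i[H,X]$ obeys $\|v\|\le2$.

Call an operator covariant if it transforms like $H$ under translations and gauge transformations. On bounded covariant operators the disorder average ${\rm tr}\,O=\mathbb E\,O_{00}$ is a trace. Let $P$ be the spectral resolution of $H$, and $f$ the Fermi function at any chemical potential and any positive temperature. For ${\rm Im}\,\omega>0$ the Kubo formula reads
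$$
\sigma(\omega)=\iint\frac{f(a)-f(b)}{b-a}\,\frac{i\,M(da,db)}{\omega+a-b},\qquad M(da,db)={\rm tr}[P(da)\,v\,P(db)\,v].\tag{1}
$$
The measure $M$ is finite, positive and symmetric, and the first fraction means $-f'(a)$ on the diagonal.

We use one of two conditions of local randomness.

(M) For every link of $\mathbb Z^2$, the flux through one adjacent plaquette has a conditional law without atoms, given the sum of the two adjacent fluxes, all other fluxes, and the site energies.

(P) The dimension is arbitrary, and every $u_x$ has a conditional law without atoms, given the other site energies and the fluxes.

Condition (M) holds for independent fluxes with any common density. It also holds for a Gaussian field of any mean whose spectral density satisfies $\int d^2q\,q^2/W_B(q)<\infty$. Indeed, the pattern $b=(+1,-1)$ on two adjacent plaquettes then lies in the Cameron–Martin space, so that $B=\xi b+B'$ with a nondegenerate Gaussian $\xi$ independent of $B'$. Our results are as follows.

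(i) *For every stationary field, the one-diffuson contribution summed over $n$, Eq. (2) below, is bounded uniformly in $\omega$. For a Gaussian field the series in $n$ converges absolutely.*

(ii) *Under (M) or (P), at any disorder strength, $M$ gives no weight to the diagonal $a=b$. Hence $\omega\sigma(\omega)\to0$ as $\omega\to0$ nontangentially, and $\mathbb E\|Xe^{-itH}\delta_0\|^2=o(t^2)$.*

(iii) *For every positive function $\varepsilon(\eta)$ tending to zero with $\eta$, there is an RMF obeying (M), with zero mean and constant $W_B(q)$, for which $\limsup_{\eta\downarrow0}\eta\,\sigma(i\eta)/\varepsilon(\eta)=\infty$.*

Statement (ii) is the main result. Its case (P) at zero field answers the question of [6] in every dimension.

We begin with (i). As in [1], two blocks, each carrying one current vertex, are joined by a diffuson with diffusion constant $D$, density of states $\nu$ and scattering time $\tau$. We keep the blocks exact in the disorder, with level broadening $\gamma=1/2\tau$:
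$$
S^L(x)=(GvG^*)_{xx},\qquad S^R(x)=(G^*vG)_{xx},\qquad G=(H-E-i\gamma)^{-1}.
$$
If $C(dq)$ is the Fourier transform of $\mathbb E\,S^L(x)S^R(0)$, the contribution is
$$
\Delta\sigma(\omega)=\frac1{2\pi}\int\frac{C(dq)}{2\pi\nu\tau^2(Dq^2-i\omega)}.\tag{2}
$$
For a Gaussian field, Wick's theorem expands $C$ in the number $n$ of lines joining the blocks. The $n$th term has the form of Eq. (1) of [1], with the averaged $n$th derivatives of $S^{L,R}$ as vertex parts. The Peierls phases automatically include the $\mathbf A^2$ vertices emphasized there.

Gauge invariance enters through the Ward identity
$$
(G_zvG_z)_{xx}=i[X,G_z]_{xx}=0,\qquad G_z=(H-z)^{-1}.\tag{3}
$$
Write $R_s=G_{E+i\gamma+is}$ and define
$$
\Lambda=G^*GvG^*+\frac1{2\gamma}\int_0^\infty\!ds\,\big(R_s^2vR_s+R_s^{*2}vR_s^*\big),\qquad\|\Lambda\|\le\frac3{\gamma^3}.
$$
We have $[H,G^*GvG^*]=GvG^*-G^*Gv$ and $[H,G_z^2vG_z]=G_zvG_z-G_z^2v$. Also, $G^*G=-(2\gamma)^{-1}\int_0^\infty(R_s^2+R_s^{*2})\,ds$. Together with (3), these identities give
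$$
S^L(x)=[H,\Lambda]_{xx}=\sum_{y:\,|y-x|=1}\lambda_{xy},\qquad\lambda_{xy}=H_{xy}\Lambda_{yx}-\Lambda_{xy}H_{yx}=-\lambda_{yx}.\tag{4}
$$
Thus in every sample $S^L$ is the divergence of a gauge-invariant stationary link field with $|\lambda|\le6\gamma^{-3}$. This parallels the familiar representation of an equilibrium current as the curl of a magnetization. Exchanging $G$ and $G^*$ gives the same statement for $S^R$.

The spectral measure of either block is therefore at most $q^2$ times a measure of mass at most $72\gamma^{-6}$. By the Schwarz inequality, $\int|C|(dq)/q^2\le72\gamma^{-6}$, and so
$$
|\Delta\sigma(\omega)|\le\frac{18}{\pi^2\nu\tau^2D\gamma^6},\qquad{\rm Im}\,\omega\ge0.\tag{5}
$$
In the Gaussian case, (4) holds separately for the Wick-ordered component of each degree $n$. These components are orthogonal, so the Schwarz inequality in $n$ bounds the sum of the absolute values of all terms by the same constant. This proves (i).

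We turn to (ii), where no diffuson is assumed. Let $v(t)=e^{itH}ve^{-itH}$ and $V_t=t^{-1}\int_0^tv(s)\,ds$. Time evolution is unitary for the norm $({\rm tr}\,O^*O)^{1/2}$. By von Neumann's ergodic theorem, $V_t$ converges in this norm to the asymptotic velocity $V$ (compare [6,10]). The limit is *the same* for $t\to+\infty$ and $t\to-\infty$.

Since $\|V_t\|\le2$, we can fix a sequence $t_n\to\infty$ such that almost surely $V_{t_n}$ and $V_{-t_n}$ converge strongly to a common limit $V$. Call configurations with this property regular. For them $V$ is self-adjoint and $\|V\|\le2$. It commutes with $H$, because $\|[H,V_t]\|\le4/|t|$.

The diagonal has $M$-weight $\lim{\rm tr}\,V_t^2={\rm tr}\,V^2$, and $\|Xe^{-itH}\delta_0\|=|t|\,\|V_t\delta_0\|$. It therefore suffices to prove $V=0$. We shall need
$$
{\rm tr}(WV)={\rm tr}(Wv),\qquad{\rm tr}[F(H)v]=0,\tag{6}
$$
for bounded covariant $W$ commuting with $H$ and bounded Borel $F$. The first identity follows from cyclicity. For the second, (3) gives $\partial_z{\rm tr}(G_zv)=0$. Hence ${\rm tr}(G_zv)$, which vanishes at infinity, is zero, and so is the measure ${\rm tr}[P(dE)v]$.

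Consider first the singular spectrum, with spectral projection $P_s$. We claim that $VP_s=0$, without using (M) or (P). The argument slices the spectrum, as in the theory of trace-class commutators [11].

Let $\chi$ be the indicator of $x_1\ge1$, and let $\Pi$ project onto the two layers $x_1=0,1$. The current between them is $J=i[H,\chi]=\Pi J\Pi$, with $\|J\|=1$. On operators covariant under transverse translations,
$$
\mathcal T(O)=\mathbb E\sum_{m\in\mathbb Z}O_{me_1,me_1}
$$
is the trace per unit transverse area. Stationarity gives ${\rm tr}(Wv)=\mathcal T(WJ)$ for covariant $W$.

Divide the energy axis into intervals $I$ of length $h$ and midpoint $E_I$. Put $P_I=P(I)P_s$ and $J_I=P_IJP_I$. Since $V$ commutes with $P_I$, Eq. (6) gives
$$
{\rm tr}(V^2P_s)=\sum_I\mathcal T(VJ_I).
$$
Moreover $J_I=i[(H-E_I)P_I,P_I\chi P_I]$, so $\|J_I\|\le h$.

Set $Y=P_I\Pi P_I$ and $Q=Y(Y+h)^{-1}$, and split
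$$
J_I=QJ_I+\big[(1-Q)P_I\Pi\big]\,J\,\big[\Pi P_I\big].
$$
Apply the norm bound to the first term and the Schwarz inequality to the second. Since $(1-Q)^2Y\le hQ$, we obtain
$$
|\mathcal T(VJ_I)|\le2h\,\mathcal T(Q)+2\big[h\,\mathcal T(Q)\,\mathcal T(Y)\big]^{1/2}.
$$

Let $\mu$ be the singular part of the spectral measure of $\delta_0$, so that $\mathcal T(Y)=2\,\mathbb E\mu(I)$. The function $k(y)=hy/(y+h)$ is concave and vanishes at zero. Cyclicity, followed by Jensen's inequality for each diagonal element, yields
$$
h\,\mathcal T(Q)=\mathcal T\big(k(\Pi P_I\Pi)\big)\le2\,\mathbb E\,k(\mu(I))\le2\,\mathbb E\min\{h,\mu(I)\}.
$$
Summing over $I$ and using $\mu(\mathbb R)\le1$, we find
$$
{\rm tr}(V^2P_s)\le4\epsilon_h+4\sqrt{\epsilon_h},\qquad\epsilon_h=\mathbb E\sum_I\min\{h,\mu(I)\}.\tag{7}
$$
All but an arbitrarily small part of $\mu$ is carried by a compact set of zero length. The intervals meeting that set have total length tending to zero with $h$. Dominated convergence gives $\epsilon_h\to0$, and hence $VP_s=0$.

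On the absolutely continuous spectrum, the idea is that $V$ must be a collision invariant for local changes of the disorder. Write this subspace as $\int^\oplus\mathcal H_E\,dE$, and let $\phi_x(E)$ be the component of $\delta_x$. For almost every $E$, the $\phi_x$ span a dense subspace of $\mathcal H_E$, and
$$
\rho_{xy}\equiv\langle\phi_x|\phi_y\rangle=\frac{(g-g^*)_{xy}}{2\pi i},\qquad g_{xy}=(G_{E+i0})_{xy}.
$$
Since $V$ commutes with $H$, it acts by self-adjoint operators $V(E)$ on the fibers.

We use the Kato–Rosenblum theorem and the stationary formula for the scattering matrix [12]. Let $H'=H+K$, with $K$ Hermitian and supported on a finite set of sites. Then the wave operators $\Omega_\pm=\text{s-lim}_{t\to\pm\infty}e^{itH'}e^{-itH}P_{ac}$ exist and map the absolutely continuous subspace of $H$ unitarily onto that of $H'$. For almost every $E$, the operator $\mathcal S=\Omega_+^*\Omega_-$ has the fiber
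$$
\mathcal S(E)=1-2\pi i\sum_{x,y}|\phi_x\rangle\,[K(1+gK)^{-1}]_{xy}\,\langle\phi_y|,\tag{8}
$$
where the matrices are restricted to the finite set. On the same set, the resolvent identity gives
$$
\rho'=(1+gK)^{-1}\rho\,(1+Kg^*)^{-1}.\tag{9}
$$

Suppose that $H$ and $H'$ both come from regular configurations, and let $\psi_1,\psi_2$ be absolutely continuous vectors of $H$. The difference $v'-v$ has finite rank, and $e^{-itH}\psi_2\to0$ weakly. By the definition of $\Omega_\pm$,
$$
\langle\Omega_\pm\psi_1|v'(t)|\Omega_\pm\psi_2\rangle-\langle\psi_1|v(t)|\psi_2\rangle\to0\qquad(t\to\pm\infty),
$$
where $v'(t)$ evolves under $H'$. Averaging between $0$ and $\pm t_n$ gives $\Omega_\pm^*V'\Omega_\pm=VP_{ac}$, with the same $V$ and $V'$ for both signs. Since $V'$ commutes with $\Omega_\pm\Omega_\pm^*=P'_{ac}$, we have $V'\Omega_\pm=\Omega_\pm V$. Therefore
$$
[V(E),\mathcal S(E)]=0\quad\text{for almost every }E.\tag{10}
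$$

To exploit (10) we must exclude accidental zeros of $\rho$. We do so by a one-parameter variation in the spirit of [13]. Fix neighbors $x,y$, and consider the family of configurations obtained by varying only $A_{xy}$ in case (M), or only $u_y$ in case (P). By assumption, the conditional law on such a family has no atoms.

Call $E$ exceptional if $\rho_{yy}>0$ and, in addition, $\rho_{xx}=0$ in case (M) or $\rho_{xy}=0$ in case (P). At an exceptional energy the positive matrix $\rho$ is diagonal on $\{x,y\}$. For any other member of the family, (9) then gives, with $\Delta=\det(1+gK)$,
$$
\rho'_{xx}=\frac{|g_{xx}K_{xy}|^2\rho_{yy}}{|\Delta|^2}\quad\text{(M)},\qquad\rho'_{xy}=-\frac{K_{yy}\,g_{xy}\,\rho_{yy}}{|\Delta|^2}\quad\text{(P)}.
$$
The analytic functions $g_{xx}$, $g_{xy}$ and $\Delta$ behave at large $z$ as $-1/z$, $-H_{xy}/z^2$ and $1$. Their boundary values are finite almost everywhere, and nonzero almost everywhere by the Luzin–Privalov theorem.

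The exceptional sets of two distinct members are thus disjoint up to a null set. Only countably many members can have an exceptional set of positive length, and these have conditional probability zero. Almost surely, then, almost no $E$ is exceptional for any pair of neighbors. Whenever $\mathcal H_E\ne0$, it follows that *every $\phi_x$ is nonzero*. In case (P), neighboring $\phi_x$ are also non-orthogonal.

We can now show that $V(E)$ is a scalar. The conditional laws have no atoms and are carried by regular configurations. Almost every configuration is therefore a limit of other regular members of each of its families. We apply (10) to countably many of these.

In case (P), Eqs. (8) and (10) say that $V(E)$ commutes with every $|\phi_y\rangle\langle\phi_y|$. Each $\phi_y$ is then an eigenvector. Neighbors are non-orthogonal and so share their eigenvalue, which makes $V(E)$ a scalar.

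In case (M), change $A_{xy}$ by $\theta$, divide (10) by $\theta$, and let $\theta\to0$ through regular configurations. We find that $V(E)$ commutes with the current $iH_{xy}|\phi_x\rangle\langle\phi_y|-iH_{yx}|\phi_y\rangle\langle\phi_x|$ on every link. Let $Z$ be a spectral projection of $V(E)$, and put $\alpha_x=Z\phi_x$ and $\beta_x=(1-Z)\phi_x$. Then
$$
H_{xy}\,|\alpha_x\rangle\langle\beta_y|=H_{yx}\,|\alpha_y\rangle\langle\beta_x|.\tag{11}
$$
If some $\beta_x=0$, then $\alpha_x\neq0$, and (11) forces $\beta_y=0$ at all neighbors. This propagates through the lattice and gives $Z=1$. In the same way, a single $\alpha_x=0$ gives $Z=0$.

In the remaining case all these vectors are nonzero. Equation (11) then requires $\alpha_y=c\,\alpha_x$ and $\beta_y=c'\beta_x$, with $c/\overline{c'}=e^{2iA_{xy}}$. Around a plaquette, the factors $c$ multiply to one, and so do the factors $c'$. Hence $e^{2iB_p}=1$, which has probability zero under (M). Thus $V(E)$ has only trivial spectral projections and is again a scalar.

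In both cases the scalar equals
$$
w(E)=\frac{{\rm Im}\,(VG_{E+i0})_{xx}}{{\rm Im}\,(G_{E+i0})_{xx}}
$$
for every $x$, and we put $w=0$ where $\mathcal H_E=0$. This expression is jointly measurable in the energy and the disorder, and invariant under gauge transformations and translations. By Fubini's theorem and ergodicity, $w(E)$ is nonrandom for almost every $E$. Since $VP_s=0$, we have $V=w(H)P_{ac}$, and (6) yields
$$
{\rm tr}\,V^2={\rm tr}[w(H)V]={\rm tr}[w(H)v]=0.
$$
This proves (ii). The use of local changes to exclude distinct invariant sectors has a classical analog in the indistinguishability of percolation clusters [14].

Finally we prove (iii), taking $u_x=0$. Let $\tilde V_\eta=\eta\int_0^\infty e^{-\eta t}v(t)\,dt$ and $c_0=\min_{|E|\le4}[-f'(E)]>0$. By (1) and the symmetry of $M$,
$$
\eta\,\sigma(i\eta)\ge c_0\iint\frac{\eta^2M(da,db)}{\eta^2+(a-b)^2}=c_0\,\mathbb E\|\tilde V_\eta\delta_0\|^2.\tag{12}
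$$
At zero field $v$ commutes with $H$, and $\|\tilde V_\eta\delta_0\|^2=2$. In an axial gauge, $H$ and $v$ converge strongly when the fluxes tend to zero pointwise.

Choose $\eta_k\downarrow0$ with $\varepsilon(\eta_k)\le4^{-k}$ for $k\ge1$. By the strong convergence, there are integers $L_k\ge1$ and numbers $r_k>0$ such that $\|\tilde V_{\eta_k}\delta_0\|^2\ge1$ whenever $|B_p|\le r_k$ within distance $L_k$ of the origin. Distances are taken in the maximum norm.

Independently for every plaquette and every $k$, place a mark of type $k$ with probability $2^{-k}L_k^{-2}$. Let $s_p$ be the minimum of $1$ and those $r_k$ for which a mark of type $k$ lies within $2L_k$ of $p$. The $k$th such event has probability at most $25\cdot2^{-k}$, so $s_p>0$ almost surely by the Borel–Cantelli lemma. Put $B_p=s_p\xi_p$, with further independent variables $\xi_p$ uniform on $[-1,1]$.

This field is a translation-covariant function of independent variables, hence stationary and ergodic. It has zero mean and uncorrelated fluxes. It satisfies (M), because given the marks the fluxes are independent and have densities. A mark of type $k$ lies within $L_k$ of the origin with probability at least $1-\exp(-4\cdot2^{-k})\ge2^{-k}$. Equation (12) then gives
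$$
\eta_k\,\sigma(i\eta_k)\ge c_0\,2^{-k}\ge c_0\,2^k\varepsilon(\eta_k),
$$
which proves (iii).

This example also shows the limits of the diagrammatic argument. Its one-diffuson contribution is finite by (i), and its $W_B$ is that of white noise, yet along a sequence of frequencies its conductivity diverges almost as $1/\omega$. The cause is rare, nearly clean regions, which a diffuson with a single $D$ does not describe. Gauge invariance and local randomness thus remove the Drude pole, and any stronger bound needs information beyond $W_B$. For the short-range Gaussian field itself we have not proved that the exact dc conductivity is finite. The absence of logarithmic antilocalization there still rests on the loop expansion [1,3,4].

PACS numbers: 73.20.Fz, 72.15.Rn

[1] A. D. Mirlin and P. Wölfle, cond-mat/0007475.

[2] D. Taras-Semchuk and K. B. Efetov, Phys. Rev. Lett. **85**, 1060 (2000).

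[3] I. V. Gornyi, A. D. Mirlin, and P. Wölfle, cond-mat/0011208.

[4] A. G. Aronov, A. D. Mirlin, and P. Wölfle, Phys. Rev. B **49**, 16609 (1994).

[5] F. Klopp, S. Nakamura, F. Nakano, and Y. Nomura, Ann. Henri Poincaré **4**, 795 (2003); L. Erdős and D. Hasler, J. Stat. Phys. **146**, 900 (2012).

[6] A. Klein and P. Müller, arXiv:0709.3498, Sec. 2.

[7] B. Simon, Commun. Math. Phys. **134**, 209 (1990).

[8] OpenAI, *Pure-Point Spectrum for the Two-Dimensional Anderson Model at Every Positive Disorder*, preprint (2026), github.com/openai/math.

[9] *Quantum diffusion at fixed weak disorder in the three-dimensional Anderson model*, arXiv:2612.44282.

[10] J. Asch and A. Knauf, Nonlinearity **11**, 175 (1998).

[11] D. Voiculescu, J. Operator Theory **2**, 3 (1979).

[12] D. R. Yafaev, *Mathematical Scattering Theory: General Theory* (AMS, Providence, 1992), Chaps. 5–7.

[13] V. Jakšić and Y. Last, Invent. Math. **141**, 561 (2000).

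[14] R. Lyons and O. Schramm, Ann. Probab. **27**, 1809 (1999).
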